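\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,a4wide,cases}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Relativistic Dyson rings with ergoregions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct stationary, asymptotically flat solutions of the Einstein--Euler equations in which a rigidly rotating fluid fills a solid torus. The equation of state is general, and the density may jump at the surface. The spacetimes have no horizon and no singularity. Their surface redshift can be arbitrarily large, and above an explicit threshold the fluid lies inside an ergoregion. The same results hold for the Einstein--Vlasov system. The proof adapts the improved vorticity method for steady vortex rings.
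\end{abstract}

\maketitle

\section{Introduction}

In general relativity a self-gravitating perfect fluid obeys the Einstein--Euler equations
\begin{equation}\label{EE}
\mathrm{Ric}-\tfrac12\mathrm{Scal}\,g=8\pi T,\qquad T=(\rho+p)\,u\otimes u+p\,g .
\end{equation}
Here $g$ is the spacetime metric, $u$ the unit velocity, $\rho$ the energy density and $p$ the pressure, in units with $G=c=1$. We describe the equation of state by means of the logarithmic enthalpy $w$:
\begin{equation}\label{eos}
\rho+p=f(w),\qquad p=F(w):=\int_0^wf .
\end{equation}
We look for stationary axisymmetric metrics
\begin{equation}\label{metric}
g=H+e^{2k}(dr^2+dz^2),
\end{equation}
where $H$ is a Lorentzian quadratic form in $(dt,d\varphi)$, and $H$ and $k$ depend only on $x=(r,z)\in\Pi=\{r>0\}$. The fluid \emph{rotates rigidly} if, for a constant $\Omega$,
\[
u=e^{-U}\xi,\qquad \xi=\partial_t+\Omega\,\partial_\varphi,\qquad e^{2U}=-g(\xi,\xi).
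\]
Put $W=\sqrt{-\det H}$ and $J=H^{-1}\nabla H$. With $a,b\in\{t,\varphi\}$ and $i,j\in\{r,z\}$, the Ricci tensor of \eqref{metric} is given by $R_{ai}=0$, $R^a{}_b=-\frac{e^{-2k}}{2W}\dv(WJ)^a{}_b$ and
\begin{equation}\label{ricci}
R_{ij}=-\Delta k\,\delta_{ij}-\frac{W_{ij}-k_iW_j-k_jW_i+\delta_{ij}\nabla k\cdot\nabla W}{W}+\frac{W_iW_j}{W^2}-\frac14\tr(J_iJ_j).
\end{equation}
Let $\Theta_{ij}$ be the trace-free part of $WR_{ij}$, and let $Q=\frac12W^{-2}|\nabla W|^2-\frac18\tr(J\cdot J)$. Then \eqref{EE} becomes the free boundary problem
\begin{numcases}{(\mathscr P)\quad}
\dv(WJ)^a{}_b=-16\pi We^{2k}\big[(\rho+p)u^au_b+\tfrac12(\rho-p)\delta^a_b\big] & in $\Pi$,\label{P1}\\
\Delta k=Q-4\pi e^{2k}(\rho+p) & in $\Pi$,\label{P2}\\
\Theta=0 & in $\Pi$,\label{P3}\\
w+U=\text{const} & in the fluid.\label{P4}
\end{numcases}
In addition, $g$ must be regular on the axis and flat at infinity. We refer to \cite{Bar,Mei} for this formulation. A solution whose fluid region is a solid torus is called a \emph{relativistic Dyson ring}. The \emph{ergoregion} of a solution is the set where $\partial_t$ is spacelike.

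In Newtonian gravity, rotating fluid rings were studied by Poincar\'e, Kowalewski and Dyson \cite{Dy}. Lichtenstein proved their existence for a homogeneous liquid (see \cite{Li}), and Ostriker \cite{Os} gave formal expansions for gases. Relativistic rings were computed numerically by Ansorg, Kleinw\"achter and Meinel \cite{AKM} and by Fischer, Horatschek and Ansorg \cite{FHA}. Their collisionless counterparts were computed by Ames, Andr\'easson and Logg \cite{AAL1,AAL2}. Ergoregions without a horizon appear in these computations, and already in those of Butterworth and Ipser \cite{BI}. Such spacetimes are the setting of the ergoregion instability of Friedman \cite{Fr} and Moschidis \cite{Mo}.

The rigorous theory covers much less. Heilig \cite{He} and Makino \cite{Ma} constructed rotating fluid stars, and Andr\'easson, Kunze and Rein \cite{AKR} constructed rotating Vlasov bodies. All of these are small perturbations of a Newtonian, spherically symmetric body. Jabiri \cite{Ja} placed a small amount of Vlasov matter around a Kerr black hole. The explicit solution of Neugebauer and Meinel \cite{NM} can have an ergoregion and no horizon, but its source is a disc of zero thickness. The survey \cite{AA} lists the construction of stationary solutions far from spherical symmetry as an open problem. We know of no existence proof for relativistic Dyson rings. Nor do we know of one for a regular, asymptotically flat fluid or Vlasov body with an ergoregion and no black hole.

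In this paper we give both. We desingularize a rotating circular string of mass $\mu$ per unit length into a ring of relative thickness $\ep$, in the regime
\[
\mu\to0,\qquad \mu\log\frac1\ep=\sigma\quad\text{with $\sigma>0$ fixed and arbitrary}.
\]
In this regime the speed of the fluid is a fixed fraction of the speed of light, and the metric near the ring stays a finite distance away from the Minkowski metric. Our starting point is the improved vorticity method, which Cao, Wan, Wang and Zhan \cite{CWWZ} used to desingularize circular vortex filaments.

Section 2 contains the statements and an outline of the method. The proofs occupy Section 3.

\section{Main results}

We write $\Delta_m=\Delta+\frac{m-2}{r}\partial_r$, which is the Laplacian of $\R^m$ acting on axisymmetric functions. We set $\jx=1+|x|$ and $x_0=(1,0)$. The subdifferential of a convex function $\Phi$ is denoted by $\partial\Phi$.

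The equation of state is subject to two conditions.
\begin{itemize}
\item[$(\mathrm f_1)$] $f=0$ on $(-\infty,0]$, and $f$ is continuous, positive and nondecreasing on $(0,\infty)$.
\item[$(\mathrm f_2)$] There are $n\ge0$ and $f_0>0$ such that $f(w)/w^n\to f_0$ as $w\to0^+$.
\end{itemize}
Only small values of $w$ will occur. The conditions admit every polytrope with exponent $\gamma>1$, for which $n=1/(\gamma-1)$. They also admit the homogeneous fluid of \cite{AKM}, for which $f(w)=f_0e^w$ for $w>0$ and $n=0$.

\begin{theorem}\label{thm}
Assume $(\mathrm f_1)$ and $(\mathrm f_2)$, and let $\sigma>0$. For every sufficiently small $\mu>0$, with $\ep=e^{-\sigma/\mu}$, there are $R,\Omega>0$ and a rigidly rotating solution of \eqref{EE}--\eqref{eos} on $\R\times\R^3$, of the form \eqref{metric}, with the following properties.
\begin{itemize}
\item[(i)] The metric lies in $W^{2,q}_{\rm loc}$ for all $q<\infty$ and is smooth in the vacuum region, which contains the axis. It is $C^2$ if $f$ is locally H\"older continuous on $\R$. In Cartesian coordinates it differs from the Minkowski metric by $O(|x|^{-1})$, and each derivative gains one power of decay. The slices $t=\mathrm{const}$ are Cauchy hypersurfaces, and every point is joined to infinity by a future-directed timelike curve.
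\item[(ii)] The fluid occupies a solid torus with cross-section $R(x_0+\ep A^\mu)$. Here $A^\mu$ is a Jordan domain with $C^1$ boundary, which converges to a disc as $\mu\to0$.
\item[(iii)] The angular velocity and the total mass $\mathcal M$ satisfy
\[
(\Omega R)^2=\frac{\sigma}{1+\sigma}+O(\sqrt\mu),\qquad \frac{\mathcal M}{2\pi R\mu}=1+2\sigma+O(\sqrt\mu).
\]
In the fluid,
\[
-g(\xi,\xi)=\frac{e^{-4\sigma}}{1+\sigma}+O(\sqrt\mu),\qquad g(\partial_t,\partial_t)=\sigma e^{4\sigma}-(1+\sigma)e^{-4\sigma}+O(\sqrt\mu).
\]
\item[(iv)] If $\sigma e^{8\sigma}>1+\sigma$, for instance if $\sigma\ge1/4$, the ergoregion is a solid torus containing the fluid. If $\sigma e^{8\sigma}<1+\sigma$, the ergoregion is empty.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
For every $\sigma>0$ and all sufficiently small $\mu$, the Einstein--Vlasov system for particles of unit mass has a stationary classical solution with properties {\rm(i)--(iv)}, where the fluid region is replaced by the region occupied by the particles.
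\end{corollary}

\begin{remark}
For small $\sigma$, (iii) gives $(\Omega R)^2\approx\mu\log(1/\ep)$, which is the leading term in the Newtonian formulas of \cite{Dy,Os}. A photon without angular momentum that leaves the surface is redshifted by the factor $e^{-U}\approx\sqrt{1+\sigma}\,e^{2\sigma}$, which is unbounded in $\sigma$. Since $0\le p\le w(\rho+p)$ and $w=O(\mu)$, the dominant and strong energy conditions hold.

Our rings are thin and $\mathcal M/R$ is small. We make no claim about thick rings, about stability, or about the black hole limit observed in \cite{AKM}.
\end{remark}

We now describe the method. In \cite{CWWZ}, which builds on Turkington \cite{Tu}, the unknown is a density of fixed mass. It is confined to a fixed region and capped at a height $\Lambda$, and its energy is penalized by the convex conjugate of $F$. The maximizer solves a truncated equation. The truncation turns out to be inactive, because a density capped at $\Lambda$ creates a potential of size only $\log\Lambda$. We use this scheme for the matter in the core of the ring. Capped densities were used for Newtonian stars in \cite{AB}.

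Two changes are needed for $(\mathscr P)$. First, we maximize with the potential frozen, as in the iteration of \cite{ET}, and we recover the metric by a fixed point theorem. This works in a strong field because, in co-rotating variables, the one large component of the metric does not enter \eqref{P1} through the square of its gradient.

Second, we fix the center of the core, at the price of a multiplier that acts as an artificial radial force. We choose $\Omega$ so that the virial identity of Bonazzola and Gourgoulhon \cite{BG} holds. The Bianchi identity then forces the multiplier to vanish. The Bianchi identity is used in a related way for elastic bodies in \cite{ABS}. Treating the far field with $\Delta_3$, $\Delta_4$ and $\Delta_5$ follows \cite{Bar,AKR}.

\section{Proofs}

Fix $f$ and $\sigma$, and let $\ep=e^{-\sigma/\mu}$, so that $\mu\log(1/\ep)=\sigma$. We construct a ring of radius one and restore the length scale at the end. Constants $C$ depend only on $f$ and $\sigma$. The parameter $\mu$ is always taken sufficiently small.

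\subsection{Variational problem}
Let $R_0=2\cdot3^{n/2}$ and $D=\{y\in\R^2:|y|<R_0\}$. Fix $\Lambda>1$ so large that
\begin{equation}\label{Lambda}
\big(2+\log(\pi\Lambda R_0^2)\big)^n<\Lambda .
\end{equation}
The admissible class is
\[
\mathcal A=\Big\{\zeta\in L^\infty(D):\ 0\le\zeta\le\Lambda,\ \ \zeta\text{ is even in }y_2,\ \ \int_D\zeta=1,\ \ \int_Dy_1\zeta=0\Big\}.
\]
Let $f_\mu(\tau)=f(\mu\tau)/(f_0\mu^n)$. Let $f_*(\tau)=\tau^n$ for $\tau>0$ and $f_*(\tau)=0$ for $\tau\le0$. Define the convex functions
\[
F_\mu(\tau)=\int_0^\tau\min\{f_\mu,\Lambda\},\qquad F_*(\tau)=\int_0^\tau\min\{f_*,\Lambda\}.
\]
By $(\mathrm f_2)$, $F_\mu\to F_*$ locally uniformly. Let $G_\mu$ be the convex conjugate of $F_\mu$. For $V\in C(\overline D)$ even in $y_2$, consider
\[
E_V(\zeta)=\int_D\big(V\zeta-G_\mu(\zeta)\big)\,dy,\qquad \zeta\in\mathcal A .
\]
Denote by $\mathcal S_\mu(V)$ the set of all $(\zeta,\alpha,c)\in\mathcal A\times\R^2$ such that
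\begin{equation}\label{EL}
\zeta\in\partial F_\mu(\psi)\quad\text{a.e. in }D,\qquad \psi=V+cy_1-\alpha .
\end{equation}

\begin{lemma}\label{le1}
The set $\mathcal S_\mu(V)$ is nonempty and convex, and its first components are exactly the maximizers of $E_V$. If $|V|\le K'$, then $|\alpha|+|c|\le C(1+K')$ on $\mathcal S_\mu(V)$.

The inclusion in \eqref{EL} is preserved under weak-$*$ limits of $\zeta$ and uniform limits of $\psi$. If $\mu\to0$ along the sequence, it holds in the limit with $F_*$ in place of $F_\mu$.
\end{lemma}

\begin{proof}
The function $\Phi(\alpha,c)=\alpha+\int_DF_\mu(V+cy_1-\alpha)$ is convex, and $\Phi(K',0)=K'$. Since $f_\mu(1)\ge1/2$, we have $F_\mu(\tau)\ge\theta(\tau-1)$ for all $\tau\in\R$ and $\theta\in[0,1/2]$. Take for $\theta$ the constants $0$ and $1/2$, and then $2/|D|$ times the indicator of a half-disc $\{\pm y_1>0\}$. This gives
\[
\Phi\ge\alpha,\qquad \Phi\ge\alpha-\frac{|D|}2(\alpha+K'+1),\qquad \Phi\ge\frac{4R_0}{3\pi}|c|-K'-1 .
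\]
As $|D|\ge4\pi$, $\Phi$ has minimizers, and they obey the stated bound.

At a minimizer $0\in\partial\Phi$. The subdifferential of the integral is the integral of the subdifferentials. Hence some measurable $\zeta$ satisfies \eqref{EL}, $\int\zeta=1$ and $\int y_1\zeta=0$. Averaging $\zeta$ with its reflection in $y_2$, we may assume $\zeta\in\mathcal A$.

Young's inequality gives $E_V(\zeta)\le\Phi(\alpha,c)$ on $\mathcal A\times\R^2$, with equality exactly when \eqref{EL} holds. Thus $\mathcal S_\mu(V)=\operatorname{argmax}E_V\times\operatorname{argmin}\Phi$, which is convex.

Finally, the inclusion in \eqref{EL} is equivalent to
\[
\int_DF_\mu(\psi+\phi)\ge\int_DF_\mu(\psi)+\int_D\zeta\phi\qquad\text{for all }\phi\in L^\infty(D),
\]
and this inequality passes to the stated limits.
\end{proof}

The next lemma shows that, in the limit $\mu\to0$, the cap, the wall $\partial D$ and the multiplier $c$ play no role.

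\begin{lemma}\label{le2}
Let $\zeta\in\mathcal A$ and $\alpha,c\in\R$. Suppose that
\[
\psi(y)=2\int_D\log\frac1{|y-y'|}\,\zeta(y')\,dy'+cy_1-\alpha
\]
satisfies $\zeta\in\partial F_*(\psi)$ a.e. in $D$. Then $c=0$, and $\psi$ equals a radial function $\psi_*$ determined by $n$. Its radial derivative is negative for $y\ne0$, it vanishes on a circle of radius $R_*\in(0,R_0)$, and $\psi_*(0)\le1+\log(\pi\Lambda R_0^2)$.
\end{lemma}

\begin{proof}
Extend $\zeta$ by zero. Then $\int y\zeta=0$ and $\psi\in C^1(\R^2)$. We first use moving planes, as in \cite{Fra}. Let $e$ be a unit vector with $ce_1\ge0$. Let $\Sigma_\tau=\{y\cdot e<\tau\}$, and let $y^\tau$ be the reflection of $y$ in $\partial\Sigma_\tau$. Consider the property
\begin{equation}\label{mp}
\zeta(y^\tau)\ge\zeta(y)\quad\text{for a.e. }y\in\Sigma_\tau .
\end{equation}
It holds for $\tau\le-R_0$, and it is a closed condition on $\tau$.

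Suppose that it holds for some $\tau<0$. Since $\int y\zeta=0$, the inequality is strict on a set of positive measure. For $y\in\Sigma_\tau$ we obtain
\[
\psi(y^\tau)-\psi(y)=2\int_{\Sigma_\tau}\log\frac{|y^\tau-y'|}{|y-y'|}\big(\zeta(y'^\tau)-\zeta(y')\big)dy'+2ce_1(\tau-y\cdot e)>0 .
\]
For $y\in\partial\Sigma_\tau$ we obtain
\[
\partial_e\psi(y)=2\int_{\Sigma_\tau}\frac{\tau-y'\cdot e}{|y-y'|^2}\big(\zeta(y'^\tau)-\zeta(y')\big)dy'+ce_1>0 .
\]
By compactness, $\psi(y^{\tau'})>\psi(y)$ on $\Sigma_{\tau'}\cap\overline D$ for all $\tau'<0$ close to $\tau$. Reflection maps $\Sigma_{\tau'}\cap D$ into $D$, and $\partial F_*$ is monotone. So \eqref{mp} holds for these $\tau'$, and therefore for all $\tau\le0$.

For $\tau=0$, the condition $\int y\zeta=0$ forces equality in \eqref{mp}. Hence $\zeta$ is symmetric about every line through the origin. It is thus radial, and it is nonincreasing by \eqref{mp}.

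Let $m(s)=\int_{|y|<s}\zeta$. Then $m(s)\ge s^2/R_0^2$ for $s\le R_0$. The function $\psi_0=\psi-cy_1$ is radial, with $\psi_0'=-2m(s)/s$.

Assume that $\zeta>0$ a.e. in $D$. Then $\psi\ge0$ on $\overline D$, so $\psi_0(R_0)\ge0$. Consequently $\psi_0\ge\frac12\log2>\frac13$ for $|y|\le R_0/2$. On this disc $\zeta\ge3^{-n}$ wherever $cy_1\ge0$, and hence everywhere by symmetry. This gives $\int\zeta\ge\pi$, which is false.

So $\{\zeta>0\}$ is a disc of radius $R_*<R_0$. We have $\psi\ge0$ in this disc and $\psi\le0$ in the rest of $D$. Thus $\psi=0$ on a circle centered at the origin, and $c=0$. Moreover,
\[
\psi(0)\le\int_0^{R_0}\frac{2\min\{1,\pi\Lambda s^2\}}s\,ds=1+\log(\pi\Lambda R_0^2).
\]
By \eqref{Lambda}, $-\Delta\psi=4\pi\psi^n$ for $|y|<R_*$. The radial solutions of this equation are $\lambda\vartheta(\lambda^{(n-1)/2}|y|)$, $\lambda>0$, for a fixed function $\vartheta$. Their mass up to the first zero is proportional to $\lambda$. Hence $\int\zeta=1$ determines $\psi$.
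\end{proof}

\subsection{The gravitational field}
We use two parametrizations of $H$, in both of which $W=rB$. The first is
\begin{equation}\label{outer}
H=-e^{2\nu}dt^2+r^2B^2e^{-2\nu}(d\varphi-\omega\,dt)^2 .
\end{equation}
In vacuum, \eqref{P1} and $Q$ become
\begin{equation}\label{outeq}
\begin{gathered}
\Delta_3\nu=-\frac{\nabla B}B\cdot\nabla\nu+\frac12W^2e^{-4\nu}|\nabla\omega|^2,\qquad \Delta_4B=0,\qquad \Delta_5\omega=\Big(4\nabla\nu-3\frac{\nabla B}B\Big)\cdot\nabla\omega,\\
Q=\frac{\partial_r\nu}r+\frac{\nabla B}B\cdot\nabla\nu-|\nabla\nu|^2+\frac14W^2e^{-4\nu}|\nabla\omega|^2 .
\end{gathered}
\end{equation}
The second is available where $\xi$ is timelike. With $\varphi'=\varphi-\Omega t$, it is
\[
H=-e^{2U}(dt+A\,d\varphi')^2+W^2e^{-2U}d\varphi'^2 .
\]
Writing $\fm=e^{2k}(\rho+p)$ and $\fp=e^{2k}p$, we find that \eqref{P1} and $Q$ become
\begin{equation}\label{ineq}
\begin{gathered}
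\Delta U=-\frac{\nabla W}W\cdot\nabla U-\frac{e^{4U}}{2W^2}|\nabla A|^2+4\pi(\fm+2\fp),\qquad \Delta_4B=16\pi B\fp,\\
\Delta A=\Big(\frac{\nabla W}W-4\nabla U\Big)\cdot\nabla A,\qquad Q=\frac{\nabla W}W\cdot\nabla U-|\nabla U|^2+\frac{e^{4U}}{4W^2}|\nabla A|^2 .
\end{gathered}
\end{equation}
Minkowski space corresponds to $B=1$, $\nu=\omega=0$, and
\[
U_0=\tfrac12\log(1-\Omega^2r^2),\qquad A_0=-\frac{\Omega r^2}{1-\Omega^2r^2}.
\]

Define $\Omega_\pm\in(0,1)$ by $\Omega_\pm^2/(1-\Omega_\pm^2)=2^{\pm1}\sigma$, and let $\Omega\in[\Omega_-,\Omega_+]$. Fix $s_0\in(0,1/4)$ with $\Omega_+(1+2s_0)<1$. Put
\[
s=|x-x_0|,\qquad d=s+\ep,\qquad O=\{s<s_0\},\qquad D_\ep=x_0+\ep D .
\]
For $s\le2s_0$, the change of variables
\[
\Psi:(\nu,B-1,\omega)\mapsto(U-U_0,\,B-1,\,A-A_0)
\]
is a diffeomorphism between neighborhoods of $0$, and it depends smoothly on $(x,\Omega)$. Let $P=P(x,\Omega)$ be its derivative at $0$. The second row of $P$ is $(0,1,0)$. Computing $g^{tt}$ in both parametrizations gives
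\begin{equation}\label{lapse}
e^{-2\nu}=e^{-2U}-\frac{A^2e^{2U}}{W^2},\qquad\text{and hence}\qquad (P^{-1})_{11}=\frac{1+\Omega^2r^2}{1-\Omega^2r^2}.
\end{equation}

We now describe $H$ by a single function $h=(h_1,h_2,h_3)$ on $\Pi$. Let $\chi(s)$ be a smooth cutoff that equals $1$ near $[0,s_0]$ and $0$ near $[2s_0,\infty)$. Define $H$ by
\begin{equation}\label{chart}
\begin{aligned}
(U-U_0,\,B-1,\,A-A_0)&=X:=Ph &&\text{in }O,\\
(\nu,\,B-1,\,\omega)&=h+\chi\,\big(\Psi^{-1}(Ph)-h\big)&&\text{in }\Pi\setminus O .
\end{aligned}
\end{equation}
The function $h$ will be small outside $O$, and there the two definitions fit together smoothly. It will not be small inside $O$.

Let the matter be supported in $O$. In each region \eqref{P1} can be solved for $\Delta h$. To first order in $h$, both lines of \eqref{chart} say that $(\nu,B-1,\omega)=h$. So the linear terms are those of \eqref{outeq} everywhere. Therefore \eqref{P1} is equivalent to
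\begin{equation}\label{heq}
\Delta_{j+2}h_j=N_j+M_j\quad(j=1,2,3),\qquad M=P^{-1}\big(4\pi(\fm+2\fp),\ 16\pi B\fp,\ 0\big),
\end{equation}
and $Q=r^{-1}\partial_rh_1+N_0$. Here $N_0,\dots,N_3$ are smooth functions of $(x,\Omega,h,\nabla h)$ that vanish to second order at $(h,\nabla h)=0$, and $N_2=0$. We write $N=(N_1,N_2,N_3)$. In $O$, the quantities $PN$ and $N_0$ are what remains of the vacuum terms in \eqref{ineq} after their Taylor polynomials of degree one in $(X,\nabla X)$ are subtracted.

Given \eqref{heq}, equation \eqref{P2} is equivalent to
\begin{equation}\label{keq}
k=\kappa-h_1,\qquad \Delta\kappa=Z:=N_0+N_1+M_1-4\pi\fm .
\end{equation}

Let $K$ and $K_1$ be constants to be chosen, with $K_1$ depending on $K$. A \emph{state} is a tuple $(\zeta,\alpha,c,q,X,h,\Omega)$, with all functions even in $y_2$ or $z$, such that:
\begin{itemize}
\item[(a)] $\zeta\in\mathcal A$, $|\alpha|+|c|\le K_1$ and $\Omega\in[\Omega_-,\Omega_+]$;
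\item[(b)] $q$ is a function on $\overline D$ with $q(0)=1$ and Lipschitz constant at most $\sqrt\mu$;
\item[(c)] $X\in C^1(\overline O;\R^3)$, $|X|\le K\mu$ on $\partial O$, and
\[
|\nabla X_1|\le K\mu d^{-1},\qquad|\nabla X_2|\le\mu^{3/2}d^{-1},\qquad|\nabla X_3|\le K\mu d^{-1/2};
\]
\item[(d)] $h\in C^1(\overline\Pi\setminus O;\R^3)$ and $|h_j|+\jx|\nabla h_j|\le K\mu\jx^{-j}$ for $j=1,2,3$.
\end{itemize}
We do not require $X$ and $h$ to match on $\partial O$, so the states form a convex set. In $O$ we write $h=P^{-1}X$, $U=U_0+X_1$ and $B=1+X_2$. Constants $C_K$ may depend on $K$ and $K_1$.

To a state we attach the functions
\begin{equation}\label{V}
V(y)=\frac{U(x_0)-U(x_0+\ep y)}\mu,\qquad \psi=V+cy_1-\alpha\qquad(y\in\overline D).
\end{equation}
By (c), $|V|\le(K+1)R_0$. We take for $K_1$ the corresponding bound in Lemma \ref{le1}. We also attach the sources
\begin{equation}\label{src}
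\fm(x_0+\ep y)=\frac\mu{\ep^2}\,q(y)\zeta(y),\qquad \fp(x_0+\ep y)=\frac{\mu^2}{\ep^2}\,q(y)F_\mu(\psi(y)),
\end{equation}
extended by zero outside $D_\ep$. Then $N_j$, $M_j$ and $Z$ are defined on $\Pi$ for every state.

\begin{lemma}\label{le3}
Let $\mathcal E=\mu^{5/2}d^{-2}+\mu^2d^{-3/2}$, so that $\int_O\mathcal E\le C\mu^{3/2}$. For every state,
\[
|(PN)_1|+\big|N_0+|\nabla X_1|^2\big|\le C_K\mathcal E,\qquad|(PN)_3|\le C_K\mu^2d^{-3/2}\qquad\text{in }O,
\]
and
\[
|N_0|+|N_1|\le C_K\mu^2\jx^{-4},\qquad|N_3|\le C_K\mu^2\jx^{-6}\qquad\text{in }\Pi\setminus O .
\]
\end{lemma}

\begin{proof}
Integrating (c) gives
\begin{equation}\label{Xsize}
|X_1|+|X_2|\le C_K\mu\log\frac1d\le C_K,\qquad|X_2|\le C_K\sqrt\mu,\qquad|X_3|\le C_K\mu .
\end{equation}
We read off the remainders from \eqref{ineq}, using $\nabla W/W=\nabla r/r+\nabla X_2/B$. This gives
\begin{align*}
|(PN)_1|+\big|N_0+|\nabla X_1|^2\big|&\le C_K\big(|\nabla X_1||\nabla X_2|+|X_2||\nabla X_2|+X_1^2+X_2^2+|\nabla X_3|^2\big),\\
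|(PN)_3|&\le C_K\big((|\nabla X_1|+|\nabla X_2|)|\nabla X_3|+|X_2||\nabla X_2|\big).
\end{align*}
The bounds in $O$ now follow from (c) and \eqref{Xsize}. For $s_0\le s\le2s_0$ all remainders are $O(|h|^2+|\nabla h|^2)$. For $s\ge2s_0$ we use \eqref{outeq} and (d).
\end{proof}

Given a state, let $\tilde h_j$ be the solution of $\Delta_{j+2}\tilde h_j=N_j+M_j$ defined by the Newtonian potential in $\R^{j+2}$. Put $\tilde X=P\tilde h$ in $O$, and
\[
\Gamma(x)=2\mu\int_D\log|x-x_0-\ep y|\,\zeta(y)\,dy .
\]

\begin{lemma}\label{le4}
There is $K$, depending only on $f$ and $\sigma$, such that for all small $\mu$ and all states, $\tilde X$ satisfies {\rm(c)} and $\tilde h$ satisfies {\rm(d)}. Moreover,
\begin{equation}\label{main}
|\nabla(\tilde X_1-\Gamma)|\le C_K\big(\mu d^{-1/2}+\mu^{3/2}d^{-1}\big)\quad\text{in }O .
\end{equation}
\end{lemma}

\begin{proof}
Let $x'\in O$. Integrate the Newtonian kernel of $\R^{j+2}$ over the sphere generated by $x'$. The resulting kernel and its gradient in $x$ are bounded, respectively, by
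\[
C\Big(1+\log_+\frac1{|x-x'|}\Big)\jx^{-j}\qquad\text{and}\qquad C\Big(1+\frac1{|x-x'|}\Big)\jx^{-j-1}.
\]
A source bounded by $\jx^{-j-3}$ has potential $O(\jx^{-j})$, with gradient $O(\jx^{-j-1})$. Splitting at $|x-x'|=d/2$, and in the last integral also at $|x'-x_0|=2d$, one finds
\begin{equation}\label{ints}
\int_{D_\ep}\frac{\ep^{-2}\,dx'}{|x-x'|}\le\frac Cd,\qquad
\int_O\frac{d(x')^{-2}\,dx'}{|x-x'|}\le\frac{C\sigma}{\mu d},\qquad
\int_O\frac{d(x')^{-3/2}\,dx'}{|x-x'|}\le\frac C{\sqrt d}.
\end{equation}

For small $\mu$ we have $|M|\le C\mu\ep^{-2}$ on $D_\ep$, with $C$ independent of $K$. By Lemma \ref{le3} and \eqref{ints}, the contribution of $N$ to the bounds below carries the factor $C_K\mu^{3/2}$ in place of $C\mu$. Hence, for small $\mu$,
\begin{equation}\label{crude}
|\tilde h_j|+\jx|\nabla\tilde h_j|\le C\mu\jx^{-j}\ \ \text{for }s\ge s_0/2,\qquad |\tilde h|+|\nabla\tilde h|\le C\mu d^{-1}\ \ \text{in }O .
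\end{equation}
This gives (d), the bound on $\partial O$ in (c), and the bound on $\nabla\tilde X_1$, all with constants independent of $K$.

Next, $\tilde X_2=\tilde h_2$, $N_2=0$ and $|M_2|\le C_K\mu^2\ep^{-2}$. Thus $|\nabla\tilde X_2|\le C_K\mu^2d^{-1}\le\mu^{3/2}d^{-1}$.

It remains to estimate $\nabla\tilde X_3$ and to prove \eqref{main}. For $s\ge s_0/2$ both follow from \eqref{crude}. Also by \eqref{crude},
\[
|\Delta\tilde X-PM-PN|\le C\mu d^{-1}\quad\text{in }O .
\]
We have $(PM)_3=0$ and $\Delta\Gamma=4\pi\mu\ep^{-2}\zeta$. Therefore Lemma \ref{le3}, (b) and \eqref{src} give
\[
|\Delta\tilde X_3|\le C\mu d^{-3/2},\qquad
|\Delta(\tilde X_1-\Gamma)|\le C_K\big(\mu^{3/2}\ep^{-2}\mathbf 1_{D_\ep}+\mathcal E+\mu d^{-3/2}\big).
\]
Both $\tilde X_3$ and $\tilde X_1-\Gamma$ are bounded by $C\mu$ on $\partial O$. The gradient of the Green function of $O$ is at most $C/|x-x'|$. Green's representation formula and \eqref{ints} now give $|\nabla\tilde X_3|\le C\mu d^{-1/2}$ and \eqref{main} for $s\le s_0/2$. We choose $K$ larger than all the constants $C$ that enter (c) and (d).
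\end{proof}

From now on $K$ is fixed. Extend $Z$ evenly in $r$, and put
\begin{equation}\label{kappa}
\kappa(x)=\frac1{2\pi}\int_{\R^2}\log|x-x'|\,Z(x')\,dx',\qquad k=\kappa-h_1,\qquad \beta=\int_\Pi Z\,dx .
\end{equation}
Define
\[
\tilde q(y)=\exp\big(2k(x_0+\ep y)-2k(x_0)\big),
\]
and let $\tilde\Omega$ be the point of $[\Omega_-,\Omega_+]$ nearest to $\Omega-\beta$.

\begin{lemma}\label{le5}
For all small $\mu$ there is a state such that
\[
(\zeta,\alpha,c)\in\mathcal S_\mu(V),\qquad q=\tilde q,\qquad X=\tilde X,\qquad h=\tilde h,\qquad\Omega=\tilde\Omega .
\]
\end{lemma}

\begin{proof}
In $O$ we have $|Z|\le C(\mu\ep^{-2}\mathbf 1_{D_\ep}+\mu^2d^{-2})$, and outside $O$ we have $|Z|\le C\mu^2\jx^{-4}$. By \eqref{ints} and (c), $|\nabla k|\le C\mu/\ep$ on $D_\ep$. So $\tilde q$ has Lipschitz constant at most $C\mu\le\sqrt\mu$. Together with Lemmas \ref{le1} and \ref{le4}, this shows that
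\[
\mathcal T:(\zeta,\alpha,c,q,X,h,\Omega)\longmapsto\mathcal S_\mu(V)\times\{(\tilde q,\tilde X,\tilde h,\tilde\Omega)\}
\]
assigns to each state a nonempty convex set of states.

For fixed $\mu$, the sources $N+M$ are bounded uniformly over all states. Hence $\tilde X$ and $\tilde h$ obey a $C^{1,1/2}$ bound that depends only on $\mu$, $f$ and $\sigma$. Restrict $\mathcal T$ to the states obeying this bound. Use the weak-$*$ topology for $\zeta$, the uniform topology for $q$, and the $C^1_{\rm loc}$ topology for $X$ and $h$. The restricted set is then nonempty, convex and compact.

The functions $M$ and $Z$ are affine in $\zeta$. So along a convergent sequence of states, $N+M$ and $Z$ converge weakly, under fixed bounded majorants with the decay stated in Lemma \ref{le3}. Consequently $\tilde h$, $\tilde X$, $\tilde q$ and $\beta$ converge. The function $V$ converges uniformly, so by Lemma \ref{le1} the graph of $\mathcal T$ is closed.

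By the theorem of Kakutani, Fan and Glicksberg \cite{Gl}, a map with closed graph and nonempty convex values on a nonempty compact convex subset of a locally convex Hausdorff space has a fixed point. This proves the lemma.
\end{proof}

\subsection{Limiting behavior and proof of Theorem \ref{thm}}
For each small $\mu$ take a state given by Lemma \ref{le5}. Now $h$ is a single function on $\Pi$, with $X=Ph$ in $O$, and $h$ and $k$ are locally of class $W^{2,m}$ for every $m<\infty$. Define $g$ by \eqref{metric}, \eqref{chart} and \eqref{kappa}. Define the matter by $\rho+p=e^{-2k}\fm$ and $p=e^{-2k}\fp$. Then \eqref{P1} and \eqref{P2} hold. Since $q=\tilde q$,
\begin{equation}\label{matter}
\rho+p=e^{-2k(x_0)}\frac\mu{\ep^2}\,\zeta,\qquad p=e^{-2k(x_0)}\frac{\mu^2}{\ep^2}\,F_\mu(\psi)\qquad\text{in }D_\ep .
\end{equation}
It remains to remove the artificial constraints and to prove \eqref{P3} and \eqref{P4}. We begin with the angular velocity.

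\begin{lemma}\label{le6}
We have $\beta=0$ and $\Omega^2/(1-\Omega^2)=\sigma+O(\sqrt\mu)$.
\end{lemma}

\begin{proof}
We have $|\nabla\Gamma|\le C\mu/d$, and
\begin{equation}\label{Gam}
\nabla\Gamma=2\mu\,\frac{x-x_0}{s^2}+O\Big(\frac{\mu\ep}{s^2}\Big)\qquad\text{for }s\ge2R_0\ep .
\end{equation}
Hence $\int_O|\nabla\Gamma|^2=8\pi\mu^2\log(1/\ep)+O(\mu^2)$. By \eqref{main}, $\|\nabla(X_1-\Gamma)\|_{L^2(O)}\le C\mu$. Therefore
\[
\int_O|\nabla X_1|^2=8\pi\sigma\mu+O(\mu^{3/2}).
\]
By \eqref{lapse} and \eqref{src},
\begin{equation}\label{M1}
\int_\Pi\fm=\mu+O(\mu^{3/2}),\qquad \int_\Pi M_1=4\pi\mu\,\frac{1+\Omega^2}{1-\Omega^2}+O(\mu^{3/2}).
\end{equation}
Lemma \ref{le3} bounds all other terms of $Z$ by $C\mu^{3/2}$ in $L^1$. Thus
\[
\beta=8\pi\mu\Big(\frac{\Omega^2}{1-\Omega^2}-\sigma\Big)+O(\mu^{3/2}).
\]
If $\Omega=\Omega_+$, then $\beta>0$ and $\tilde\Omega<\Omega$. If $\Omega=\Omega_-$, then $\beta<0$ and $\tilde\Omega>\Omega$. So $\Omega$ is an interior point of $[\Omega_-,\Omega_+]$, and $\tilde\Omega=\Omega$ gives $\beta=0$.
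\end{proof}

Next we remove the cap and the wall.

\begin{lemma}\label{le7}
As $\mu\to0$, $\psi\to\psi_*$ in $C^1(\overline D)$. For small $\mu$, the set $A^\mu=\{\psi>0\}$ is a $C^1$ Jordan domain compactly contained in $D$, and it converges to $\{|y|<R_*\}$. Moreover,
\begin{equation}\label{eosl}
\rho+p=\lambda f(\mu\psi),\qquad p=\lambda F(\mu\psi)\qquad\text{a.e. in }D_\ep,\qquad \lambda:=\frac{\mu^{1-n}e^{-2k(x_0)}}{f_0\,\ep^2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{V} and \eqref{main},
\[
\nabla V=\nabla\Big(2\int_D\log\frac1{|y-y'|}\,\zeta(y')\,dy'\Big)+O(\sqrt\mu)\quad\text{on }\overline D,\qquad V(0)=0 .
\]
Every sequence $\mu\to0$ has a subsequence along which $\zeta$ converges weakly-$*$ and $(\alpha,c)$ converges. Along it, $\psi$ converges in $C^1(\overline D)$. By Lemma \ref{le1}, the limit satisfies the hypotheses of Lemma \ref{le2}, so it equals $\psi_*$.

The function $\psi_*$ is negative on $\partial D$ and has nonzero radial derivative on its zero circle. This proves the assertions on $A^\mu$ and shows that $\{\psi=0\}$ is a null set. Also $\psi\le2+\log(\pi\Lambda R_0^2)$ for small $\mu$. By \eqref{Lambda} and $(\mathrm f_2)$ we get $f_\mu(\psi)<\Lambda$. Hence \eqref{EL} reduces to $\zeta=f_\mu(\psi)$ a.e., and \eqref{matter} becomes \eqref{eosl}.
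\end{proof}

Finally we remove the artificial force.

\begin{lemma}\label{le8}
We have $c=0$ and $\Theta=0$. On the axis, $e^k=Be^{-\nu}$.
\end{lemma}

\begin{proof}
Away from the fluid, elliptic regularity in $\R^3$, $\R^4$, $\R^5$ and $\R^2$ shows that $h$ and $\kappa$ are smooth, even functions of $r$ across the axis. Since $\beta=0$ and $Z=O(\jx^{-4})$, we have $\kappa=O(\jx^{-1})$. By rescaled interior estimates, each derivative of $h_j$ or $\kappa$ gains one power of decay.

For $s\ge2s_0$ we have $\kappa=k+\nu$, and \eqref{ricci} shows that $\Theta$ is the trace-free part of
\begin{equation}\label{Theta}
-W_{ij}+\kappa_iW_j+\kappa_jW_i-2W\nu_i\nu_j+\tfrac12W^3e^{-4\nu}\omega_i\omega_j,\qquad W=rB .
\end{equation}
Extend $\Theta_{rr}=-\Theta_{zz}$ oddly and $\Theta_{rz}$ evenly in $r$. By \eqref{Theta}, the extension is smooth across the axis and
\begin{equation}\label{decay}
\Theta=O(|x|^{-2})\quad\text{as }|x|\to\infty .
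\end{equation}

By \eqref{P1} and \eqref{P2}, the tensor $\mathrm{Ric}-\frac12\mathrm{Scal}\,g-8\pi T$ has only $ij$ components, and these equal $\Theta_{ij}/W$. Since they are trace-free, the $j$ component of its divergence is $e^{-2k}W^{-1}\partial_i\Theta_{ij}$. The contracted Bianchi identity holds for $g$ in the sense of distributions, as one sees by smoothing $H$ and $k$.

By Lemma \ref{le7}, $p$ is Lipschitz on $\Pi$, with $\nabla p=(\rho+p)\nabla_x(\mu\psi)$ in $D_\ep$. The $j$ component of the divergence of $T$ is therefore, by \eqref{V},
\[
\partial_jp+(\rho+p)\partial_jU=\frac{\mu c}\ep\,(\rho+p)\,\delta_{jr}.
\]
It follows that
\begin{equation}\label{bianchi}
\partial_i\Theta_{ir}=-\frac{8\pi\mu c}\ep\,W\fm,\qquad\partial_i\Theta_{iz}=0\qquad\text{in }\Pi .
\end{equation}

The distribution $\partial_i\Theta_{ir}$ on $\R^2$ is even in $r$ and has no mass on the axis. Integrate it over a large disc. By \eqref{decay} the boundary flux tends to zero, so $c\int_\Pi W\fm=0$. Since $W\fm\ge0$ and $W\fm\not\equiv0$, we obtain $c=0$.

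Now \eqref{bianchi} says that $\Theta_{rr}-i\Theta_{rz}$ is an entire function of $r+iz$. It vanishes by \eqref{decay} and Liouville's theorem. On the axis, \eqref{Theta} gives $0=\Theta_{rz}=B\,\partial_z(\kappa-\log B)$. Both $\kappa$ and $\log B$ tend to zero at infinity, so $\kappa=\log B$ on the axis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Put $w=\mu\psi$ in $D_\ep$ and $w=0$ elsewhere. Since $c=0$, $w+U$ is constant in $D_\ep$. Hence $(\mathscr P)$ holds, with $\lambda f$ in place of $f$. Equation \eqref{EE} is invariant under $(g,\rho,p)\mapsto(\lambda g,\rho/\lambda,p/\lambda)$. We apply this scaling and multiply the coordinates $t,r,z$ by $R=\sqrt\lambda$. This restores the equation of state \eqref{eos}, leaves the Cartesian components of $g$ unchanged, and divides $\Omega$ by $R$. It therefore suffices to check (i)--(iv) before scaling, with $R=1$. Part (ii) is Lemma \ref{le7}.

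Let $\tau=\mu\log(1/d)\in(0,\sigma]$ in $O$. We have $\Gamma=-2\tau+O(\mu)$. Integrating \eqref{main} from $\partial O$ and using \eqref{Xsize}, we get
\begin{equation}\label{final}
U=U_0-2\tau+O(\sqrt\mu),\qquad B=1+O(\sqrt\mu),\qquad A=A_0+O(\mu)\qquad\text{in }O .
\end{equation}

\emph{Proof of} (i). By \eqref{final},
\[
-g^{tt}=e^{-2U}-\frac{A^2e^{2U}}{W^2}=\frac{e^{4\tau}-\Omega^2r^2e^{-4\tau}}{1-\Omega^2r^2}+O(\sqrt\mu)\ge\frac12\qquad\text{in }O .
\]
So \eqref{outer} is valid on all of $\Pi$, and $\nu$, $\log B$, $r\omega$ and $k$ are bounded. In Cartesian coordinates $(x^1,x^2,z)$,
\[
e^{2k}dr^2+r^2B^2e^{-2\nu}d\varphi^2=e^{2k}\big((dx^1)^2+(dx^2)^2\big)+\frac{B^2e^{-2\nu}-e^{2k}}{r^2}\,(x^1dx^2-x^2dx^1)^2 .
\]
The numerator on the right is smooth and even in $r$ near the axis, and it vanishes there by Lemma \ref{le8}. Hence $g$ is smooth across the axis. The decay of $h$, $\kappa$ and their derivatives gives asymptotic flatness. If $f$ is locally H\"older continuous, so are the sources in \eqref{heq} and \eqref{keq}, and $g\in C^2$ by Schauder theory.

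The slices $t=\mathrm{const}$ are spacelike, and causal curves have bounded coordinate speed. So the slices are Cauchy hypersurfaces. Curves with $d\varphi/dt=\omega$, constant $z$ and small constant $dr/dt>0$ are timelike and reach infinity.

\emph{Proof of} (iii). The formula for $\Omega$ is Lemma \ref{le6}. The mass is defined by $\nu\sim-\mathcal M/|x|$ at infinity. By \eqref{heq}, \eqref{M1} and Lemma \ref{le3},
\[
\mathcal M=\frac12\int_\Pi r(N_1+M_1)\,dx=2\pi\mu(1+2\sigma)+O(\mu^{3/2}).
\]
In $O$ we have
\begin{equation}\label{gtt}
g(\partial_t,\partial_t)=-e^{2U}(1-\Omega A)^2+\Omega^2W^2e^{-2U}=\frac{\Omega^2r^2e^{4\tau}-e^{-4\tau}}{1-\Omega^2r^2}+O(\sqrt\mu).
\end{equation}
At each point of $O$, either $s\le\mu$, so that $r=1+O(\mu)$, or $\tau=O(\sqrt\mu)$. In both cases Lemma \ref{le6} gives
\begin{equation}\label{gtt2}
g(\partial_t,\partial_t)=\sigma e^{4\tau}-(1+\sigma)e^{-4\tau}+O(\sqrt\mu).
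\end{equation}
In the fluid $\tau=\sigma+O(\mu)$. The last two formulas in (iii) now follow from \eqref{final} and \eqref{gtt2}.

\emph{Proof of} (iv). Outside $O$ we have $g(\partial_t,\partial_t)=-1+O(\mu)$. The main term in \eqref{gtt2} increases with $\tau$ and has a unique zero $\tau_0>0$. If $\sigma e^{8\sigma}<1+\sigma$, then $\tau_0>\sigma$ and the ergoregion is empty.

If $\sigma e^{8\sigma}>1+\sigma$, then $\tau_0<\sigma$. Fix $0<\delta<\min\{\tau_0,\sigma-\tau_0\}$. For small $\mu$, $g(\partial_t,\partial_t)$ is positive where $\tau\ge\tau_0+\delta$, in particular in the fluid. It is negative where $\tau\le\tau_0-\delta$.

In the annulus between these two regions, both $s$ and $\ep/s$ are exponentially small in $1/\mu$. There \eqref{main}, \eqref{Gam} and (c) give
\[
\partial_sU=(2+o(1))\frac\mu s,\qquad|\nabla A|+|\nabla W|=o\Big(\frac\mu s\Big).
\]
The middle expression in \eqref{gtt} has $U$-derivative at most $-1/C$. Hence $g(\partial_t,\partial_t)$ has negative derivative along every ray from $x_0$ in this annulus. The cross-section of the ergoregion is therefore a star-shaped Jordan domain.
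\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\phi(\tau)=(1-\tau)_+^\ell$ with $\ell>1$, and define
\[
\rho(w)=4\pi\int_1^\infty\phi(e^{-w}E)\,E^2(E^2-1)^{1/2}dE,\qquad p(w)=\frac{4\pi}3\int_1^\infty\phi(e^{-w}E)\,(E^2-1)^{3/2}dE .
\]
Since $\partial_w[\phi(e^{-w}E)]=-E\,\partial_E[\phi(e^{-w}E)]$, integration by parts gives $p'=\rho+p$. The function $f=\rho+p$ is $C^1$ and satisfies $(\mathrm f_1)$ and $(\mathrm f_2)$ with $n=\ell+3/2$. Take the solution of Theorem \ref{thm} for this $f$. Its metric is $C^2$.

In the tube with cross-section $RD_\ep$ we have $w=U_s-U$ for a constant $U_s$. For future-directed unit vectors $v$ based in this tube, put
\[
\mathfrak f(v)=\phi\big(-e^{-U_s}g(\xi,v)\big)=\phi(e^{-w}E),\qquad E=-g(u,v)\ge1 ,
\]
and put $\mathfrak f=0$ elsewhere. Since $w<0$ near the boundary of the tube, $\mathfrak f$ is $C^1$. It is constant along geodesics because $\xi$ is a Killing field, so it solves the Vlasov equation. It is isotropic in the rest frame of $u$. Its energy-momentum tensor is therefore that of a perfect fluid with velocity $u$, energy density $\rho(w)$ and pressure $p(w)$, and the Einstein equations hold by Theorem \ref{thm}.
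\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} E. Ames and H. Andr\'easson, Stationary solutions to the axisymmetric Einstein--Vlasov system: present status and open problems, Philos. Trans. Roy. Soc. A 382 (2024).

\bibitem{AAL1} E. Ames, H. Andr\'easson and A. Logg, On axisymmetric and stationary solutions of the self-gravitating Vlasov system, Class. Quantum Grav. 33 (2016), 155008.

\bibitem{AAL2} E. Ames, H. Andr\'easson and A. Logg, Cosmic string and black hole limits of toroidal Vlasov bodies in general relativity, Phys. Rev. D 99 (2019), 024012.

\bibitem{ABS} L. Andersson, R. Beig and B. G. Schmidt, Static self-gravitating elastic bodies in Einstein gravity, Comm. Pure Appl. Math. 61 (2008), 988--1023.

\bibitem{AKR} H. Andr\'easson, M. Kunze and G. Rein, Rotating, stationary, axially symmetric spacetimes with collisionless matter, Comm. Math. Phys. 329 (2014), 787--808.

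\bibitem{AKM} M. Ansorg, A. Kleinw\"achter and R. Meinel, Relativistic Dyson rings and their black hole limit, Astrophys. J. 582 (2003), L87--L90.

\bibitem{AB} J. F. G. Auchmuty and R. Beals, Variational solutions of some nonlinear free boundary problems, Arch. Rational Mech. Anal. 43 (1971), 255--271.

\bibitem{Bar} J. M. Bardeen, Rapidly rotating stars, disks, and black holes, in: Black Holes (Les Houches 1972), Gordon and Breach, 1973.

\bibitem{BG} S. Bonazzola and E. Gourgoulhon, A virial identity applied to relativistic stellar models, Class. Quantum Grav. 11 (1994), 1775--1784.

\bibitem{BI} E. M. Butterworth and J. R. Ipser, On the structure and stability of rapidly rotating fluid bodies in general relativity I, Astrophys. J. 204 (1976), 200--223.

\bibitem{CWWZ} D. Cao, J. Wan, G. Wang and W. Zhan, Asymptotic behavior of global vortex rings, arXiv preprint, 2019.

\bibitem{Dy} F. W. Dyson, The potential of an anchor ring, Philos. Trans. Roy. Soc. London A 184 (1893), 43--95 and 1041--1106.

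\bibitem{ET} A. Eydeland and B. Turkington, A computational method of solving free-boundary problems in vortex dynamics, J. Comput. Phys. 78 (1988), 194--214.

\bibitem{FHA} T. Fischer, S. Horatschek and M. Ansorg, Uniformly rotating rings in general relativity, Mon. Not. R. Astron. Soc. 364 (2005), 943--947.

\bibitem{Fra} L. E. Fraenkel, An Introduction to Maximum Principles and Symmetry in Elliptic Problems, Cambridge University Press, 2000.

\bibitem{Fr} J. L. Friedman, Ergosphere instability, Comm. Math. Phys. 63 (1978), 243--255.

\bibitem{Gl} I. L. Glicksberg, A further generalization of the Kakutani fixed point theorem, with application to Nash equilibrium points, Proc. Amer. Math. Soc. 3 (1952), 170--174.

\bibitem{He} U. Heilig, On the existence of rotating stars in general relativity, Comm. Math. Phys. 166 (1995), 457--493.

\bibitem{Ja} F. E. Jabiri, Stationary axisymmetric Einstein--Vlasov bifurcations of the Kerr spacetime, arXiv preprint, 2022.

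\bibitem{Li} L. Lichtenstein, Gleichgewichtsfiguren rotierender Fl\"ussigkeiten, Springer, 1933.

\bibitem{Ma} T. Makino, On slowly rotating axisymmetric solutions of the Einstein--Euler equations, J. Math. Phys. 59 (2018), 102502.

\bibitem{Mei} R. Meinel, M. Ansorg, A. Kleinw\"achter, G. Neugebauer and D. Petroff, Relativistic Figures of Equilibrium, Cambridge University Press, 2008.

\bibitem{Mo} G. Moschidis, A proof of Friedman's ergosphere instability for scalar waves, Comm. Math. Phys. 358 (2018), 437--520.

\bibitem{NM} G. Neugebauer and R. Meinel, General relativistic gravitational field of a rigidly rotating disk of dust: solution in terms of ultraelliptic functions, Phys. Rev. Lett. 75 (1995), 3046--3047.

\bibitem{Os} J. Ostriker, The equilibrium of self-gravitating rings, Astrophys. J. 140 (1964), 1067--1087.

\bibitem{Tu} B. Turkington, On steady vortex flow in two dimensions I, II, Comm. Partial Differential Equations 8 (1983), 999--1030 and 1031--1071.

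\end{thebibliography}

\end{document}
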